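# A proof of Soltan's conjecture on covering a convex body by smaller homothets

Claude

*Autonomous unpublished manuscript*

**Abstract.** V. Soltan conjectured in 1990 that if a convex body in $\mathbb R^d$ is covered by smaller positive homothetic copies of itself, then the homothety ratios sum to at least $d$. We prove the conjecture for every convex body in every dimension. More generally, we show that the Minkowski sum of the pieces of such a covering fits in no homothet of ratio less than $d$. The proof combines an exchange lemma for Minkowski sums and a parity argument. Using the additivity of the outer coefficient of a simplex, we also lower the covering factor for non-separable families of homothets from $(d+1)/2$ to $2\ln(d+1)$.

## 1. Introduction

A *convex body* is a compact convex set $K\subset\mathbb R^d$ with non-empty interior. A *smaller homothet* of $K$ is a set $x+\lambda K$ with $0<\lambda<1$.

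V. Soltan conjectured in 1990 that whenever $K$ is covered by smaller homothets, their ratios satisfy $\sum_i\lambda_i\ge d$. This is Conjecture 2 in Section 3.2 of Brass, Moser and Pach [6]. To my knowledge, the best previous results are the following (see also the accounts in [2, 8]).

- Soltan and Vásárhelyi [13] proved the conjecture for $d=2$, and for coverings by exactly $d+1$ homothets.
- Naszódi [12] proved the asymptotic bound $\sum_i\lambda_i\ge(1-o(1))d$ as $d\to\infty$.
- Glazyrin [7] proved the conjecture for Euclidean balls.

For general bodies the conjecture was open in every dimension $d\ge3$. We prove it in full.

**Theorem 1.** *Let $K\subset\mathbb R^d$ be a convex body. If $K\subseteq\bigcup_{i=1}^n(x_i+\lambda_iK)$ and $0<\lambda_i<1$ for all $i$, then*
$$\lambda_1+\dots+\lambda_n\ge d .$$

The bound is attained by simplices and cannot be improved for any smooth body (Section 6). Theorem 1 is a special case of a statement about Minkowski sums in which the pieces need not be convex.

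**Theorem 2.** *Let a convex body $K\subset\mathbb R^d$ be covered by non-empty compact sets $X_1,\dots,X_n$, each contained in a smaller homothet of $K$. If*
$$X_1+\dots+X_n\subseteq x+rK$$
*for some $x\in\mathbb R^d$ and $r\ge0$, then $r\ge d$.*

**Method.** The *outer coefficient* of a set $X$ with respect to $K$ is the least $r$ such that a translate of $rK$ contains $X$. Bakaev, Brunck and Yehudayoff [3] base their lower bounds on the depth of polytopes on the following fact: for a simplex, the outer coefficient is linear in the support function of $X$, and hence additive under Minkowski sums. They also show that only simplices have this property.

The Minkowski-sum formulation in Theorem 2 follows their viewpoint, and we phrase the last step of its proof in their terms, measuring all the pieces with one simplex, possibly degenerate, chosen according to the covering. The proof has two main steps.

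1. An exchange lemma (Section 3) gives, for a suitably connected subfamily of the pieces, a single vector $z$ such that $z+dy$ lies in their Minkowski sum whenever $y$ lies in $d$ of them.
2. A parity argument (Section 4) finds such a subfamily whose $d$-fold points on $\partial K$ have outer normals with the origin in their convex hull. These normals define the simplex.

Section 7 applies their additivity idea to a problem of Bezdek and Lángi. It is independent of Theorems 1 and 2.

## 2. Simplex functionals

Write $[n]=\{1,\dots,n\}$. For a non-empty compact set $X\subset\mathbb R^d$, let $h_X(u)=\max_{x\in X}\langle x,u\rangle$ be its support function.

A *simplex functional* is a map of the form
$$V(X)=\sum_{j=0}^d h_X(u_j),\qquad\text{where } u_0+\dots+u_d=0 .$$
If the $u_j$ span $\mathbb R^d$, then $V$ is a positive multiple of the outer coefficient with respect to a simplex with outer facet normals $u_j$; see [3, 4]. We also allow degenerate tuples, including zero vectors.

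The corresponding properties of support functions give, for $r\ge0$,
$$V(X+Y)=V(X)+V(Y),\qquad V(x+rX)=rV(X),\qquad X\subseteq Y\Rightarrow V(X)\le V(Y). \tag{1}$$
Since $V$ vanishes on single points, $V(X)\ge0$ for every non-empty compact $X$.

## 3. An exchange lemma

Call two $(d+1)$-element subsets of $[n]$ *adjacent* if they share $d$ elements. A family of $(d+1)$-element sets is *connected* if it is non-empty and its adjacency graph is connected.

**Lemma 3.** *Let $X_1,\dots,X_n\subseteq\mathbb R^d$. Let $\mathcal D$ be a connected family of $(d+1)$-element subsets of $[n]$ such that $\bigcap_{i\in I}X_i\ne\emptyset$ for every $I\in\mathcal D$. Put $A=\bigcup_{I\in\mathcal D}I$. Then there is a vector $z\in\mathbb R^d$ such that*
$$z\in\sum_{i\in A\setminus F}X_i\qquad\text{for every }F\subset A\text{ with }|F|=d .$$

*Proof.* Order $\mathcal D$ as $I_1,\dots,I_m$ so that each set after the first is adjacent to an earlier one. Choose $w_t\in\bigcap_{i\in I_t}X_i$, and put $A_t=I_1\cup\dots\cup I_t$. We construct by induction a vector $z_t$ with the required property for $A_t$.

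For $t=1$, each set $A_1\setminus F$ has one element, so $z_1=w_1$ works.

Let $t>1$. If $A_t=A_{t-1}$, take $z_t=z_{t-1}$. Otherwise adjacency gives $A_t=A_{t-1}\cup\{k\}$ for a single new index $k\in I_t$. Take $z_t=z_{t-1}+w_t$, and let $F\subset A_t$ have $d$ elements.

*Case $k\notin F$.* Then $z_{t-1}\in\sum_{i\in A_{t-1}\setminus F}X_i$ and $w_t\in X_k$. Adding these gives the claim.

*Case $k\in F$.* Since $|I_t|=d+1$, there is an index $j\in I_t\setminus F$. As $j\ne k$, we have $j\in A_{t-1}$. The set $F'=(F\setminus\{k\})\cup\{j\}$ is a $d$-element subset of $A_{t-1}$, and
$$A_t\setminus F=(A_{t-1}\setminus F')\sqcup\{j\}.$$
Now $z_{t-1}\in\sum_{i\in A_{t-1}\setminus F'}X_i$ and $w_t\in X_j$. Adding these gives the claim. $\square$

The lemma extends the familiar fact that $X\cup Y\subseteq X+Y-w$ when $w\in X\cap Y$.

## 4. Finding the connected family

For a family $\mathcal D$ of $(d+1)$-element sets, let $\partial\mathcal D$ be the family of $d$-element sets contained in an odd number of members of $\mathcal D$.

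**Lemma 4.** *Let $K$ and $X_1,\dots,X_n$ be as in Theorem 2. There is a connected family $\mathcal D$ of $(d+1)$-element subsets of $[n]$ with the following properties.*

*(a) $\bigcap_{i\in I}X_i\ne\emptyset$ for every $I\in\mathcal D$.*

*(b) For each $F\in\partial\mathcal D$ one can choose a point $y_F\in\partial K\cap\bigcap_{i\in F}X_i$ and an outer unit normal $u_F$ of $K$ at $y_F$, in such a way that*
$$0\in\operatorname{conv}\{u_F:F\in\partial\mathcal D\}.$$

The proof uses the parity count from Sperner's lemma and the following standard fact about the Brouwer degree.

> Let $0\in\operatorname{int}K$, and let $g:K\to\mathbb R^d$ be continuous. Suppose that $g|_{\partial K}$ is homotopic to the inclusion within $\mathbb R^d\setminus\{0\}$. Then $g$ has degree $1$ at $0$. In particular, if $g$ has finitely many zeros and is a local homeomorphism at each of them, then the number of zeros is odd.

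*Proof of Lemma 4.*

**Step 1: a vector for each piece.** Translate so that $0\in\operatorname{int}K$, and write $X_i\subseteq x_i+\lambda_iK$ with $0<\lambda_i<1$. Choose $c>0$ such that
$$(1-\lambda_i)h_K(u)\ge3c$$
for all $i$ and all unit vectors $u$.

Choose vectors $v_i$ with $|v_i-x_i|<c$ in general position: any $d$ or fewer of them are linearly independent, and any $d+1$ are affinely independent. Put $\Delta_I=\operatorname{conv}\{v_i:i\in I\}$. Then $0\notin\Delta_I$ whenever $|I|\le d$.

For every unit vector $u$,
$$w\in X_i\ \text{ and }\ \langle w,u\rangle\ge h_K(u)-c\quad\Longrightarrow\quad\langle v_i,u\rangle>0. \tag{2}$$
Indeed, $\langle w,u\rangle\le\langle x_i,u\rangle+\lambda_ih_K(u)$, so $\langle x_i,u\rangle\ge2c$, and therefore $\langle v_i,u\rangle>c$.

**Step 2: a labelled triangulation.** Let $M\in\{K,\partial K\}$, and let $I\subseteq[n]$ be non-empty with $M\cap\bigcap_{i\in I}X_i=\emptyset$. By compactness,
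$$\min_{y\in M}\ \max_{i\in I}\ \operatorname{dist}(y,X_i)>0 .$$
Choose $\delta\in(0,c)$ smaller than all these finitely many numbers.

Identify $K$ with a $d$-simplex by a radial homeomorphism, and transfer to $K$ a triangulation so fine that all its simplices have diameter less than $\delta$ in $K$. Label each vertex $w$ by an index $i$ with $w\in X_i$. The choice of $\delta$ ensures the following.

- If $I$ is the set of labels of a simplex, then $\bigcap_{i\in I}X_i\neq\emptyset$.
- If that simplex lies in $\partial K$, then $\partial K\cap\bigcap_{i\in I}X_i\ne\emptyset$.

Let $\mathcal C$ be the family of $(d+1)$-element sets that occur as the label set of an odd number of $d$-simplices. Every member of $\mathcal C$ satisfies the intersection condition in (a).

We claim that
$$F\in\partial\mathcal C\quad\Longrightarrow\quad\partial K\cap\bigcap_{i\in F}X_i\ne\emptyset. \tag{3}$$
Fix $F\in\partial\mathcal C$. Count the pairs $(\sigma,\tau)$ in which $\sigma$ is a $d$-simplex and $\tau$ is a facet of $\sigma$ with label set $F$. A simplex $\sigma$ contributes one pair if its label set properly contains $F$, two if its label set equals $F$, and none otherwise. Since $F\in\partial\mathcal C$, the total is odd.

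On the other hand, an interior $\tau$ lies in two $d$-simplices, and a boundary $\tau$ lies in one. Hence some boundary simplex has label set $F$. This proves (3).

**Step 3: an odd number of simplices contain the origin.** Define $g:K\to\mathbb R^d$ by sending each vertex with label $i$ to $v_i$ and extending affinely in the barycentric coordinates of each simplex.

Let $y\in\partial K$, and let $u$ be an outer unit normal of $K$ at $y$. Every vertex $w$ of a simplex containing $y$ satisfies $\langle w,u\rangle\ge h_K(u)-c$. By (2), $\langle g(y),u\rangle>0$. Also $\langle y,u\rangle=h_K(u)>0$. So the straight-line homotopy between $g|_{\partial K}$ and the inclusion avoids $0$.

By general position, $g$ has exactly one zero in each $d$-simplex whose label set $I$ satisfies $|I|=d+1$ and $0\in\Delta_I$, and it has no other zeros. Each zero is interior to its simplex, and $g$ is a local homeomorphism there. The number of zeros is therefore odd. Consequently
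$$\#\{I\in\mathcal C:0\in\Delta_I\}\ \text{ is odd.}$$

**Step 4: choosing a component.** Split $\mathcal C$ into the connected components of its adjacency graph. For some component $\mathcal D$,
$$\#\{I\in\mathcal D:0\in\Delta_I\}\ \text{ is odd.} \tag{4}$$
This $\mathcal D$ satisfies (a).

All members of $\mathcal C$ containing a given $d$-element set lie in the same component. Hence $\partial\mathcal D\subseteq\partial\mathcal C$. By (3), for each $F\in\partial\mathcal D$ we may choose $y_F\in\partial K\cap\bigcap_{i\in F}X_i$ and an outer unit normal $u_F$ of $K$ at $y_F$. Applying (2) with $w=y_F$ gives
$$\langle p,u_F\rangle>0\qquad\text{for all }p\in\Delta_F. \tag{5}$$

**Step 5: the normals surround the origin.** Call $e\ne0$ *generic* if it is not in the linear span of any $d-1$ or fewer of the $v_i$. Generic vectors are dense in $\mathbb R^d$.

Fix a generic $e$, and consider the ray $R=\{te:t\ge0\}$. It misses $\Delta_J$ whenever $|J|\le d-1$. If $|F|=d$, the affine hull of $\Delta_F$ does not contain $0$. So $R$ can meet $\Delta_F$ only transversally, in one relative interior point.

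Thus, for $I\in\mathcal D$, the ray meets exactly one facet of $\Delta_I$ if $0\in\Delta_I$, and zero or two facets otherwise. By (4), the total number of these incidences over $I\in\mathcal D$ is odd. A $d$-element set outside $\partial\mathcal D$ contributes an even number of incidences. Hence $R$ meets $\Delta_F$ for some $F\in\partial\mathcal D$, and then $\langle e,u_F\rangle>0$ by (5). In particular, $\partial\mathcal D\neq\emptyset$.

Suppose that $0\notin\operatorname{conv}\{u_F:F\in\partial\mathcal D\}$. By separation, the vectors $e$ with $\langle e,u_F\rangle<0$ for all $F\in\partial\mathcal D$ form a non-empty open set. That set contains a generic vector, which contradicts the preceding paragraph. This proves (b). $\square$

## 5. Proofs of Theorems 1 and 2

*Proof of Theorem 2.* Assume that $0\in\operatorname{int}K$. Take $\mathcal D$, $y_F$ and $u_F$ from Lemma 4, and then $A$ and $z$ from Lemma 3. Put $S=\sum_{i\in A}X_i$.

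Let $F\in\partial\mathcal D$. Then $z\in\sum_{i\in A\setminus F}X_i$, and $y_F$ belongs to each of the $d$ sets $X_i$ with $i\in F$. Therefore $z+d\,y_F\in S$. Since $\langle y_F,u_F\rangle=h_K(u_F)$, we obtain
$$h_S(u_F)\ge\langle z,u_F\rangle+d\,h_K(u_F). \tag{6}$$
The vector $z$ here does not depend on $F$.

By Lemma 4(b) and Carathéodory's theorem, there are $F_0,\dots,F_d\in\partial\mathcal D$, with repetitions allowed, and numbers $c_j\ge0$, not all zero, such that $\sum_jc_ju_{F_j}=0$. Because $h_K(u_{F_j})>0$, we can scale the $c_j$ so that the simplex functional
$$V(X)=\sum_{j=0}^dh_X(c_ju_{F_j})$$
satisfies $V(K)=1$.

Multiply (6) for $F=F_j$ by $c_j$ and sum over $j$. The terms containing $z$ cancel, leaving $V(S)\ge d$. By (1) and the non-negativity of $V$,
$$r=V(x+rK)\ \ge\ \sum_{i=1}^nV(X_i)\ \ge\ \sum_{i\in A}V(X_i)=V(S)\ \ge\ d. \tag{7}$$
This proves the theorem. $\square$

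*Proof of Theorem 1.* Apply Theorem 2 to $X_i=x_i+\lambda_iK$. Since $K$ is convex,
$$\sum_iX_i=\sum_ix_i+\Big(\sum_i\lambda_i\Big)K ,$$
so $\sum_i\lambda_i\ge d$. $\square$

## 6. Sharpness

Let $\gamma(K)$ be the infimum of $\sum_i\lambda_i$ over all finite coverings of $K$ by smaller homothets. Theorem 1 determines this number for a large class of bodies. The example in (i) below is well known, and the construction in (ii) follows an idea of Glazyrin [7, 8].

**Corollary 5.** *Let $d\ge2$.*

*(i) If $K$ is a simplex, then $\gamma(K)=d$ and the infimum is attained.*

*(ii) If $K$ has a unique supporting hyperplane at every boundary point, then $\gamma(K)=d$.*

*(iii) If $K$ is strictly convex, then every finite covering of $K$ by smaller homothets has $\sum_i\lambda_i>d$.*

*Proof.* (i) Let $t_0,\dots,t_d$ be barycentric coordinates on $K$. The $d+1$ sets $K\cap\{t_j\ge1/(d+1)\}$ cover $K$, and each is a homothet of ratio $d/(d+1)$.

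(ii) Assume that $0\in\operatorname{int}K$. The function $h_K$ is differentiable almost everywhere. So there is a direction $u$ for which the faces of $K$ in directions $u$ and $-u$ are single points $a$ and $b$. Let $w_1,\dots,w_d$ be the vertices of a $(d-1)$-simplex in $u^\perp$ with centroid $0$.

Cover $a$ and $b$ by the interiors of two homothets of ratio $\varepsilon\in(0,1)$. Let $M$ be the compact part of $K$ outside these interiors.

At a point $y\in M\cap\partial K$, the unique outer normal is not parallel to $u$, so it has positive inner product with some $w_i$. Hence $y-tw_i\in\operatorname{int}K$ for all small $t>0$. The same conclusion is immediate when $y\in\operatorname{int}K$.

The relatively open sets $K\cap(tw_i+\operatorname{int}K)$ increase as $t\downarrow0$. By compactness, $M\subseteq\bigcup_i(tw_i+\operatorname{int}K)$ for some $t>0$. By compactness again, $M\subseteq\bigcup_i(tw_i+\lambda K)$ for some $\lambda<1$. Thus $\gamma(K)<d+2\varepsilon$ for every $\varepsilon\in(0,1)$, and Theorem 1 gives $\gamma(K)=d$.

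(iii) Suppose that $\sum_i\lambda_i=d$. Then equality holds throughout (7), and hence in (6) for some $F$. For each $i\in F$, the point $y_F$ must then maximize $\langle\cdot,u_F\rangle$ over $x_i+\lambda_iK$.

By strict convexity the only maximizer is $x_i+\lambda_iy_F$. So
$$x_i+\lambda_iK=y_F+\lambda_i(K-y_F)\qquad(i\in F).$$
These $d\ge2$ sets are nested. Deleting the smallest leaves a covering with total ratio less than $d$, contrary to Theorem 1. $\square$

## 7. An application of additivity: non-separable families

A finite family of non-empty compact convex sets is *non-separable* if no hyperplane disjoint from all the members has members on both sides. Equivalently, every linear functional maps the union of the family onto an interval.

Let $\Lambda_d$ be the least number such that every non-separable family of positive homothets $x_i+\tau_iK$ of a convex body $K\subset\mathbb R^d$ is covered by a translate of $\Lambda_d(\sum_i\tau_i)K$.

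Goodman and Goodman [9] conjectured that the factor $1$ suffices. Bezdek and Lángi [5] disproved this, showed that $\Lambda_d\le d$, and asked whether $\Lambda_d$ is bounded. The best previous upper bound known to me is $(d+1)/2$, due to Akopyan, Balitskiy and Grigorev [1]. Lian, Xue and Yuan [10] showed that $\Lambda_2>1.063$.

**Theorem 6.** *Let $L_1,\dots,L_n\subset\mathbb R^d$ be a non-separable family of non-empty compact convex sets. Then $\bigcup_iL_i$ is contained in a translate of $C_d(L_1+\dots+L_n)$, where*
$$C_d=2\sum_{k=2}^{d+1}\frac1k\le2\ln(d+1).$$
*In particular, $\Lambda_d\le C_d$.*

We have $C_d<(d+1)/2$ for all $d\ge5$.

*Proof.*

**Reduction to simplex functionals.** We use a form of Lutwak's containment criterion [11]: if $L$ and $M$ are non-empty compact convex sets and $V(L)\le V(M)$ for every simplex functional $V$, then a translate of $M$ contains $L$.

To see this, note that $L\subseteq x+M$ means $\langle x,u\rangle\ge h_L(u)-h_M(u)$ for all $u$. Suppose these half-spaces have no common point $x$. Those given by plus and minus the coordinate vectors have compact intersection, so some finite subfamily has no common point. By Helly's theorem, some $d+1$ of them have none. Farkas' lemma then gives a simplex functional with $V(L)>V(M)$.

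So fix $u_0,\dots,u_d$ with sum $0$, and let $V$ be their simplex functional. Put
$$L=\operatorname{conv}\bigcup_iL_i,\qquad t_i=V(L_i)\ge0,\qquad T=\sum_it_i .$$
By additivity, $T=V(L_1+\dots+L_n)$. It therefore suffices to prove that $V(L)\le C_dT$.

**Connected systems of intervals.** For $B\subseteq\{0,\dots,d\}$, define
$$a_i(B)=\sum_{j\in B}h_{L_i}(u_j),\qquad H(B)=\max_i a_i(B).$$
Then $V(L)=\sum_jH(\{j\})$ and $a_i(B^c)=t_i-a_i(B)$.

Since $\sum_{j\in B}u_j=-\sum_{j\notin B}u_j$, the functional $\langle\cdot,\sum_{j\in B}u_j\rangle$ maps $L_i$ into the interval
$$P_i(B)=[a_i(B)-t_i,\ a_i(B)].$$
The images of the $L_i$ have connected union, and so $\bigcup_iP_i(B)$ is connected as well.

For $s\ge0$, let $J_B(s)=\{i:a_i(B)\ge H(B)-s\}$. This set is non-empty. We claim that
$$J_B(s)=[n]\qquad\text{or}\qquad\sum_{i\in J_B(s)}t_i>s. \tag{8}$$
If $J_B(s)\ne[n]$, put $b=\max_{i\notin J_B(s)}a_i(B)$, so that $b<H(B)-s$. By connectedness, $(b,H(B)]$ is covered by the intervals $P_i(B)$ with $i\in J_B(s)$. Their lengths are the $t_i$, which proves (8).

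**Merging blocks.** Consider a partition of $\{0,\dots,d\}$ into $k\ge3$ blocks. By (8), the $k$ sets $J_B(T/k)$ cannot be pairwise disjoint. Choose distinct blocks $B,B'$ and an index $i\in J_B(T/k)\cap J_{B'}(T/k)$. Then
$$H(B\cup B')\ge a_i(B)+a_i(B')\ge H(B)+H(B')-\frac{2T}k .$$
So merging $B$ and $B'$ lowers the sum of $H$ over the blocks by at most $2T/k$.

Start with the partition into singletons, and merge in this way until two blocks $B$ and $B^c$ remain. The sum
$$H(B)+H(B^c)=\max_ia_i(B)-\min_i\big(a_i(B)-t_i\big)$$
is the length of the interval $\bigcup_iP_i(B)$, and is therefore at most $T$. Hence
$$V(L)\le T+\sum_{k=3}^{d+1}\frac{2T}{k}=C_dT .$$
This proves the containment. For $L_i=x_i+\tau_iK$, the Minkowski sum is a translate of $(\sum_i\tau_i)K$, which gives $\Lambda_d\le C_d$. $\square$

Theorem 6 does not decide whether $\Lambda_d$ is bounded. That question of Bezdek and Lángi remains open.
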